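\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Dev}{Dev}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cU}{\mathscr{U}}
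\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Kleinian groups in higher dimension]{Kleinian groups of automorphisms in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, the groups of automorphisms of a projective manifold which act freely, properly discontinuously and cocompactly on a Stein domain with quotient of general type. The manifold is a compact Hermitian symmetric space, and the domain is the product of a bounded symmetric domain with components of classical Kleinian groups. We deduce a converse to the Borel embedding theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Kleinian groups on projective varieties}

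\subsubsection{Definitions}
Following Zhao \cite{Zha21}, a \emph{birational Kleinian group} is a quadruple $(Y,\Gamma,U,X)$ of the following kind. The variety $Y$ is smooth, connected and projective over $\CC$, and $\Gamma$ is an infinite subgroup of $\Bir(Y)$. The set $U\subset Y$ is connected and open for the Euclidean topology. The group $\Gamma$ acts on it by biholomorphisms, freely and properly discontinuously, and $X=U/\Gamma$ is compact. A \emph{geometric conjugation} is a birational conjugation which is biholomorphic on $U$.

When $\Gamma\subset\Aut(Y)$ we speak of a \emph{Kleinian group of automorphisms}. We do not ask that $\Gamma$ lie in the identity component $\Aut^0(Y)$. A priori $Y$ may have no vector field at all, and $\Gamma$ may contain automorphisms of positive entropy.

Two constructions give quotients of general type.
\begin{enumerate}
\item $\Omega$ is a bounded symmetric domain, placed in its compact dual $\Omega^\vee$ by the Borel embedding, and $\Gamma_0$ is a torsion free cocompact lattice in $\Aut(\Omega)$.
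\item $\Gamma_i\subset\PGL(2,\CC)$ is a torsion free classical Kleinian group, and $D_i\subset\PP^1$ is an invariant component of its domain of discontinuity such that $D_i/\Gamma_i$ is a compact curve of genus at least two.
\end{enumerate}
We call a Kleinian group of automorphisms \emph{standard} if there is an isomorphism $Y\cong\Omega^\vee\times(\PP^1)^r$ which identifies $U$ with $\Omega\times D_1\times\cdots\times D_r$, and a finite index subgroup of $\Gamma$ with $\Gamma_0\times\Gamma_1\times\cdots\times\Gamma_r$. We allow $r=0$, and we allow $\Omega$ to be a point.

\subsubsection{Surfaces and homogeneous models}
The problem of classifying birational Kleinian groups is attributed in \cite{Zha21} to Yau, Bogomolov and Cantat. That paper solves it for surfaces, under a restriction on loxodromic elements. Its main tools are the action of the Cremona group on an infinite dimensional hyperbolic space and Brunella's list of regular foliations. Both are particular to dimension two.

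The classification results that we know in higher dimension start from a homogeneous variety $Y$ and a subgroup $\Gamma$ of a Lie group acting transitively on it. For projective spaces and Hermitian symmetric spaces they are due to Kobayashi--Ochiai \cite{KO81}, Mok--Yeung \cite{MY93}, Klingler \cite{Kli01} and Jahnke--Radloff \cite{JR15}. For other models see Biswas--McKay \cite{BM24} and McKay \cite{McK25}; the latter proves that a projective manifold of general type with a holomorphic parabolic geometry is locally Hermitian symmetric. Our main task is to show that homogeneity is automatic.

\subsubsection{Uniformization}
Several theorems say that a domain with a compact quotient is symmetric as soon as its shape is regular enough. This is known for smoothly bounded domains (Wong \cite{Won77}, Rosay \cite{Ros79}), for bounded domains with $C^{1,1}$ boundary (Zimmer \cite{Zim19}) and for bounded convex domains (Frankel \cite{Fra89}). The semialgebraic case was raised by Koll\'ar--Pardon \cite{KP12} and is treated in the recent preprint \cite{OAI26}. Here the algebraic assumption bears on the group, and nothing is assumed about the boundary of $U$. That boundary is a fractal in many standard examples.

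\subsection{Main results}

\begin{maintheorem}\label{thmA}
Let $(Y,\Gamma,U,X)$ be a Kleinian group of automorphisms, of any dimension. Suppose that $U$ is Stein and that $X$ is projective of general type. Then $(Y,\Gamma,U,X)$ is standard. In particular $Y$ is a compact Hermitian symmetric space and $X$ is locally symmetric.
\end{maintheorem}

Every standard example satisfies the hypotheses, so this is a complete classification. The hypotheses hold whenever $U$ is biholomorphic to a bounded domain of $\CC^n$, by the classical theorems of Siegel and Kodaira. Neither can be omitted, as one sees by taking the product of a standard example with a fixed curve of genus two, or with $\CC\subset\PP^1$ and a lattice of translations.

The Borel embedding compactifies a bounded symmetric domain in such a way that its automorphisms, up to finite index, extend. This property turns out to characterize symmetric domains.

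\begin{maincor}\label{corB}
Let $X$ be a projective manifold of general type whose universal cover $\widetilde X$ contains no compact curve. Suppose that $\widetilde X$ is an open subset of a projective variety $Y$ and that the deck transformations extend to automorphisms of $Y$. Then $\widetilde X$ is biholomorphic to a bounded symmetric domain.
\end{maincor}

This applies to every aspherical manifold of general type. For instance, the universal covers of the negatively curved manifolds of Stover--Toledo \cite{ST22}, which exist in every dimension $\geq2$, have no equivariant projective compactification.

The next statement concerns the birational groups which are called elliptic in dimension two.

\begin{maincor}\label{corC}
Let $(Y,\Gamma,U,X)$ be a birational Kleinian group with $U$ Stein and $X$ projective of general type. Suppose that a birational map conjugates a finite index subgroup of $\Gamma$ into $\Aut^0(Y')$ for some projective variety $Y'$. Then a finite index subgroup of $\Gamma$ is geometrically conjugate to a standard one.
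\end{maincor}

The starting point of the proofs is an extension to all dimensions of the cohomological form of Bers' area inequality \cite{Ber67}. We write $b_p^{(2)}$ for the $L^2$-Betti numbers of the covering $U\to X$.

\begin{maintheorem}\label{thmD}
Let $(Y,\Gamma,U,X)$ be a Kleinian group of automorphisms of dimension $n$ with $K_X$ ample. Then for every $m\geq1$
\[
\chi(X,K_X^{m+1})\leq\sum_{q=0}^n b^{(2)}_{n-q}\cdot h^q(Y,K_Y^{-m}).
\]
\end{maintheorem}

We do not solve the whole classification problem. In dimension $\geq3$ our method leaves open the birational groups which are neither geometrically conjugate to groups of automorphisms nor covered by Corollary \ref{corC}. It also leaves open the quotients which are not of general type and the domains which are not Stein.

\subsection{Strategy and plan}

\subsubsection{Strategy}
Ahlfors \cite{Ahl64} and Bers \cite{Ber67} extend an invariant Beltrami differential by zero to the Riemann sphere and solve the $\db$-equation there. In dimension $n$ we do the same with $(0,n)$-forms with values in $K^{-m}$, which are closed for degree reasons. Thus the pluricanonical forms of $X$ are accounted for by cohomology of $X$ with coefficients in the finite dimensional $\Gamma$-modules $H^q(Y,K_Y^{-m})$. We know nothing about these modules. However, after tensoring with $\ell^2(\Gamma)$ only their dimensions matter, by a theorem of Boschheidgen--Jaikin-Zapirain. This gives Theorem \ref{thmD}.

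The same construction shows that $\Gamma$ is virtually a discrete subgroup of a reductive group. When $U$ is Stein we deduce that $b_p^{(2)}=0$ for $p<n$. Only the term $q=0$ then survives in Theorem \ref{thmD}. So $K_Y^{-1}$ is big and $\Aut(Y)$ is a linear algebraic group. A proportionality principle forces a closed orbit of this group to meet $U$. Applying the inequality a second time, on that orbit, we find that it has dimension $n$. Hence $Y$ is a flag variety, and K\"ahler--Einstein geometry finishes the proof.

\subsubsection{Plan}
Section \ref{secL2} collects facts on $L^2$-cohomology. The inequality is proved in Section \ref{secBers}, linearity in Section \ref{secLinear} and the vanishing theorem in Section \ref{secVanishing}. In Section \ref{secHomogeneous} we prove that $Y$ is homogeneous, and in Section \ref{secFlag} we treat flag varieties. The results are put together in Section \ref{secProofs}.

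\section{Preliminaries on $L^2$-cohomology}\label{secL2}

\subsection{Dimension}
Let $\Gamma$ be a countable group. It acts on the left on $\ell^2=\ell^2(\Gamma)$, and its von Neumann algebra $\cN$ acts on the right. Let $\cU\supset\cN$ be the algebra of affiliated operators. We use the following facts from \cite[Chapters 6 and 8]{Luc02}.
\begin{enumerate}
\item Every $\cN$-module has a dimension, and dimension is additive in exact sequences. The dimension of a submodule of a Hilbert module is the von Neumann dimension of its closure.
\item The ring $\cU$ is flat over $\cN$, and $\ell^2\otimes_\cN\cU=\cU$. If $M\otimes_\cN\cU=0$ then $\dim M=0$. An element of $\cN$ which is injective on $\ell^2$ is invertible in $\cU$.
\end{enumerate}

\subsection{Twisted Betti numbers}
Let $U\to X$ be a Galois covering of a compact manifold, with group $\Gamma$. Let $V$ be a complex local system of finite rank on $X$, not necessarily trivial on $U$. We denote by $\overline H^p(V)$ the reduced $L^2$ de Rham cohomology of $U$ with coefficients in $V$, for metrics pulled back from $X$, and by $b_p(V)$ its dimension. Thus $b_p(\CC)=b_p^{(2)}$.

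By the $L^2$ de Rham theorem (see \cite[Chapter 1]{Luc02}), $\overline H^p(V)$ is naturally the reduced cohomology of the cellular cochain complex of $X$ with coefficients in $V\otimes\ell^2$. The differentials of this complex are matrices over $\CC[\Gamma]$. By (1) above, the unreduced group $H^p(X,V\otimes\ell^2)$ also has dimension $b_p(V)$.

\begin{theorem}[Boschheidgen--Jaikin-Zapirain {\cite[Theorem 1.1]{BJ22}}]\label{BJ}
Let $\Gamma$ be sofic, for example residually finite, and let $\sigma:\Gamma\to\GL(k,\CC)$ be a representation. Substituting $\sigma(\gamma)\gamma$ for $\gamma$ in a matrix over $\CC[\Gamma]$ multiplies its von Neumann rank by $k$. Consequently
\[
b_p(V\otimes V')=\dim V'\cdot b_p(V)
\]
for every local system $V$ on $X$ and every finite dimensional representation $V'$ of $\Gamma$.
\end{theorem}

We will apply this to subgroups of $\Aut(Y)$ by means of the following result.

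\begin{theorem}[Bass--Lubotzky \cite{BL83}]\label{BL}
A finitely generated group of automorphisms of a complex algebraic variety is residually finite and virtually torsion free.
\end{theorem}

\subsection{Families of complexes}

\begin{lemma}\label{family}
Let $d_t$ be a smooth family of differentials on a finite sequence of finitely generated Hilbert $\cN$-modules, with Betti numbers independent of $t$. Then the derivative $\dot d$ at $t=0$ maps $\ker d_0$ into $\overline{\im d_0}$.
\end{lemma}
\begin{proof}
We work in a fixed degree. The rank of $d_t$ is determined by the Betti numbers, so it is constant. Let $Q$ be the orthogonal projection onto $(\im d_0)^\perp$, and suppose that $Q\dot d$ is nonzero on $\ker d_0$. By the spectral theorem there is a closed submodule $A\subset\ker d_0$ of positive dimension on which $Q\dot d$ is bounded below. There is also a closed submodule $B\subset(\ker d_0)^\perp$ on which $d_0$ is bounded below, with $\dim B>\rk d_0-\dim A$.

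Let $t\neq0$ be small, and let $a+b\in A\oplus B$ be a unit vector killed by $d_t$. Then $d_0b+t\dot d(a+b)=O(t^2)$, so $b=O(t)$. Applying $Q$ gives $Q\dot da=O(t)$, so $a=O(t)$. This is absurd. Hence $d_t$ is injective on $A\oplus B$ and $\rk d_t>\rk d_0$, a contradiction.
\end{proof}

\section{An inequality of Bers type}\label{secBers}

In this section $(Y,\Gamma,U,X)$ is a Kleinian group of automorphisms. We fix a smooth connected $\Gamma$-invariant subvariety $W\subset Y$ of dimension $k\geq1$ which meets $U$; the case $W=Y$ is allowed. Put $U_W=U\cap W$. Then $X_W=U_W/\Gamma$ is a compact submanifold of $X$, possibly disconnected. We assume that $K_{X_W}$ is ample. We fix $m\geq1$ and put $L=K_W^{-m}$.

\subsection{Extension by zero}
Let $C^q$ be the space of square integrable $(0,q)$-forms on $W$ with values in $L\otimes\ell^2$ whose $\db$ is square integrable. The group $\Gamma$ acts diagonally on the complex $C^\bullet$, and $\cN$ acts through $\ell^2$. Tensoring the Hodge decomposition of $W$ with $\ell^2$ gives an equivariant isomorphism
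\begin{equation}\label{cohomologyC}
H^q(C^\bullet)=V^q\otimes\ell^2,\qquad V^q=H^q(W,L).
\end{equation}

Let $\cD^q$ be the sheaf on $X_W$ of $\Gamma$-invariant $(0,q)$-forms on $U_W$ with values in $L\otimes\ell^2$ which are locally square integrable together with their $\db$. Taking the coefficient of the identity of $\Gamma$ identifies the global sections of $\cD^\bullet$ with the $L^2$ Dolbeault complex of $L$ on $U_W$, for an invariant metric. Let $\cH$ be its reduced cohomology in the top degree $k$. Serre duality identifies harmonic forms of this degree with square integrable holomorphic sections of $K^{m+1}$ on $U_W$. By Atiyah's index theorem \cite{Ati76} and the Kodaira vanishing theorem on the complete manifold $U_W$,
\begin{equation}\label{dimH}
\dim\cH=\chi(X_W,K_{X_W}^{m+1}).
\end{equation}
This number is positive for large $m$.

\begin{lemma}\label{extension}
The restriction map $(C^k)^\Gamma\to\cH$ has dense image.
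\end{lemma}
\begin{proof}
Let $v_W$ be a smooth volume form on $W$ and $v$ a smooth invariant volume form on $U_W$, and put $\tau=v_W/v$. The function $S(x)=\sum_{\gamma\in\Gamma}\tau(\gamma x)$ descends to $X_W$, and
\[
\int_{X_W}S\,v=\int_{U_W}v_W<\infty .
\]
So for a large constant $M$ the invariant set $E=\{S\leq M\}$ has positive measure in every component of $U_W$.

Let $\mu$ be a global section of $\cD^k$ which vanishes outside $E$. We give $L$ the metrics induced by the two volume forms. The $L^2$ density of a scalar $(0,k)$-form does not depend on a metric, so $|\mu|_W^2\,v_W=\tau^m|\mu|^2\,v$. Therefore
\[
\int_{U_W}|\mu|_W^2\,v_W=\int_{X_W}|\mu|^2\sum_\gamma\tau(\gamma x)^m\,v\leq M^m\int_{X_W}|\mu|^2\,v<\infty .
\]
The extension of $\mu$ by zero is thus an invariant square integrable form on $W$. It has top degree, so it lies in $(C^k)^\Gamma$.

A harmonic form orthogonal to all such $\mu$ vanishes almost everywhere on $E$. The corresponding holomorphic section of $K^{m+1}$ then vanishes on a set of positive measure in each component of $U_W$, and is zero.
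\end{proof}

\subsection{The inequality}
The $\Gamma$-modules $C^q$ define a complex of local systems on $X$. We denote its hypercohomology by $\HH^*(X,C^\bullet)$. An element of $(C^k)^\Gamma$ is an invariant cocycle, so it has a class in the group hypercohomology $\HH^k(\Gamma,C^\bullet)$.

\begin{lemma}\label{factorization}
The map of Lemma \ref{extension} factors as a composition of $\cN$-linear maps
\[
(C^k)^\Gamma\longrightarrow\HH^k(\Gamma,C^\bullet)\longrightarrow\HH^k(X,C^\bullet)\longrightarrow\cH .
\]
\end{lemma}
\begin{proof}
The second arrow is induced by $\pi_1(X)\to\Gamma$. A local section of the local system $C^q$ on $X_W$ is a locally constant equivariant function $\sigma$ from an invariant open subset of $U_W$ to $C^q$. Associate to it the form whose germ at $x$ is the germ of $\sigma(x)$ at $x$. This defines a morphism of complexes of sheaves $C^\bullet\to\cD^\bullet$ on $X_W$. The sheaves $\cD^q$ are fine, so their hypercohomology is computed by global sections. The third arrow is restriction to $X_W$, followed by this morphism and by the projection to reduced cohomology. An invariant form is sent to its restriction to $U_W$, as required.
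\end{proof}

\begin{proposition}\label{bers}
Let $b_p^{(2)}$ be the $L^2$-Betti numbers of $U\to X$. Then
\[
\chi(X_W,K_{X_W}^{m+1})\leq\sum_{q=0}^k b_{k-q}^{(2)}\cdot h^q(W,K_W^{-m}).
\]
\end{proposition}
\begin{proof}
By Lemmas \ref{extension} and \ref{factorization} the image of $\HH^k(X,C^\bullet)$ in $\cH$ is dense, so $\dim\cH\leq\dim\HH^k(X,C^\bullet)$. By \eqref{cohomologyC} there is a spectral sequence
\[
H^p(X,V^q\otimes\ell^2)\Longrightarrow\HH^{p+q}(X,C^\bullet),
\]
whence $\dim\cH\leq\sum_qb_{k-q}(V^q)$. The group $\Gamma$ is a quotient of $\pi_1(X)$, so it is finitely generated. We conclude by Theorems \ref{BL} and \ref{BJ} and by \eqref{dimH}.
\end{proof}

Theorem \ref{thmD} is the case $W=Y$.

\section{Kleinian groups are linear}\label{secLinear}

In this section $(Y,\Gamma,U,X)$ is a Kleinian group of automorphisms of dimension $n$, the group $\Gamma$ is torsion free, and $K_X$ is ample.

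\subsection{Solvable normal subgroups}
The next proof adapts the vanishing theorem of Cheeger--Gromov \cite{CG86} for groups with an infinite amenable normal subgroup.

\begin{lemma}\label{nosolvable}
Every solvable normal subgroup of $\Gamma$ is trivial.
\end{lemma}
\begin{proof}
Otherwise $\Gamma$ has an abelian normal subgroup $A$ containing an element $a$ of infinite order. Let $V$ be a finite dimensional representation of $\Gamma$. In a suitable basis of $V$, the element $a-1$ acts on $V\otimes\cU$ by a triangular matrix with diagonal entries $\lambda a-1$, where $\lambda\in\CC^*$. These are invertible in $\cU$ because $a$ has no eigenvector in $\ell^2$. So $H^*(\langle a\rangle,V\otimes\cU)=0$. The Hochschild--Serre spectral sequences of $\langle a\rangle\lhd A$ and of $A\lhd\Gamma$ give $H^*(\Gamma,V\otimes\cU)=0$.

Take $W=Y$ and $m$ large in Section \ref{secBers}. By \eqref{cohomologyC} and flatness, the cohomology groups of $C^\bullet\otimes_\cN\cU$ are the $V^q\otimes\cU$. Hence $\HH^n(\Gamma,C^\bullet\otimes_\cN\cU)=0$. Since $X$ is a finite complex,
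\[
\HH^n(X,C^\bullet\otimes_\cN\cU)=\HH^n(X,C^\bullet)\otimes_\cN\cU .
\]
By Lemma \ref{factorization}, every element of $(C^n)^\Gamma$ therefore has zero image in $\cH\otimes_\cN\cU$. So the image of $(C^n)^\Gamma$ in $\cH$ has dimension zero. This contradicts Lemma \ref{extension} and \eqref{dimH}.
\end{proof}

\subsection{A discrete semisimple representation}

\begin{proposition}\label{linear}
The group $\Gamma$ has a faithful semisimple representation $\Gamma\to\GL(N,\CC)$ with discrete image.
\end{proposition}
\begin{proof}
Suppose that $\Gamma$ is discrete in a Lie group $H$, and let $R$ be a closed connected solvable normal subgroup of $H$. By Auslander's theorem \cite[Theorem 8.24]{Rag72}, the identity component $M$ of the closure of the image of $\Gamma$ in $H/R$ is solvable. The preimage of $M$ in $\Gamma$ is solvable and normal, hence trivial by Lemma \ref{nosolvable}, and it has dense image in $M$. So $\Gamma$ embeds discretely in $H/R$. We use this remark twice.

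First take $H=\Aut(Y)$, in which $\Gamma$ is discrete because it acts properly on $U$. Let $R$ be the solvable radical of $\Aut^0(Y)$, and let $\mathfrak s$ be the Lie algebra of the semisimple algebraic group $\Aut^0(Y)/R$. Consider the representation of $H/R$ on $\NS(Y)_\CC\oplus\mathfrak s$. The action on $\NS(Y)_\CC$ preserves a lattice, and its kernel has finitely many components by the theorem of Fujiki and Lieberman \cite{Lie78}. On that kernel the adjoint action on $\mathfrak s$ is a proper map. So the restriction of this representation to $\Gamma$ has discrete image and finite, hence trivial, kernel.

Now let $H$ be the Zariski closure of this image and $R$ its unipotent radical. Then $\Gamma$ is discrete and Zariski dense in the reductive group $H/R$. Any faithful algebraic representation of $H/R$ has the required properties.
\end{proof}

\section{Vanishing below the middle degree}\label{secVanishing}

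\subsection{Statement and notation}
Kleinian groups play no role in this section. We need the following auxiliary result.

\begin{theorem}\label{vanishing}
Let $X$ be a projective manifold of dimension $n$ and $U\to X$ a Galois covering with group $\Gamma$. Suppose that $U$ is Stein and that $\Gamma$ has a faithful semisimple representation $V$ with discrete image. Then $b_p^{(2)}=0$ for $p<n$.
\end{theorem}

The proof ends with Gromov's argument for K\"ahler hyperbolic manifolds \cite{Gro91}. For linear groups, the vanishing of $L^2$ holomorphic forms was studied by Jost--Zuo \cite{JZ00} and Deng--Wang \cite{DW24}. We need forms of all types, so we give a proof.

We use the theory of harmonic bundles of Corlette and Simpson \cite{Cor88,Sim92}. Let $(E,\db,\theta)$ be the polystable Higgs bundle of $V$, of rank $N$. For $s\in\RR$ the Higgs bundle $(E,\db,\varphi_s)$, with $\varphi_s=e^s\theta$, has a harmonic metric $h_s$. We can choose $h_s$ to depend smoothly on $s$, by the implicit function theorem on each stable summand. Omitting the index $s$, we write
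\[
D'=\partial_h+\varphi^*,\qquad D''=\db+\varphi,\qquad D=D'+D''.
\]
Then $D$ is flat and $D'^2=D''^2=0$. The forms $\varphi$ and $\varphi^*$ are killed by both $\partial_h$ and $\db$. Let $V_s$ be the local system defined by $D_s$, so that $V_0=V$. For $s\neq0$ it need not be trivial on $U$. The $(1,1)$-form
\[
\omega_s=i\tr(\varphi_s\wedge\varphi_s^*)
\]
on $X$ is closed and semipositive.

\subsection{A K\"ahler class}

\begin{lemma}\label{kahlerclass}
There is a smooth function $\psi$ on $X$ such that $\omega=\omega_0+i\partial\db\psi$ is a K\"ahler form.
\end{lemma}
\begin{proof}
By the criterion of Demailly--P\u aun \cite{DP04} for projective manifolds, it suffices to show that $\int_Z\omega_0^{\dim Z}>0$ for every irreducible subvariety $Z$ of positive dimension. If this fails, then $\theta:TZ\to\End E$ has a kernel at every smooth point of $Z$. Near a point where its rank is maximal, we obtain a holomorphic disk on which $\theta$ vanishes.

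The metric $h_0$ is an equivariant real analytic map $f:U\to\GL(N,\CC)/\mathrm U(N)$ whose differential is a multiple of $\theta+\theta^*$. It is proper because $\Gamma$ has discrete image and $X$ is compact. So a lift of the disk lies in a fiber of $f$, which is a compact real analytic subset of $U$. But $U$ embeds in some $\CC^M$, and by Diederich--Forn\ae ss \cite[Theorem 4]{DF78} a compact real analytic subset of $\CC^M$ contains no germ of complex curve.
\end{proof}

\subsection{Classes which act by zero}
Let $\cA\subset H^2(X,\CC)$ be the subspace of classes whose cup product is zero on $\overline H^*(\CC)$. A dot will denote a derivative with respect to $s$. Thus $\dot D$ is a $D$-closed $1$-form with values in $\End V_s$.

\begin{lemma}\label{cupzero}
For every $s$ the map $\overline H^p(\CC)\to\overline H^{p+1}(\End V_s)$ given by $\alpha\mapsto\dot D\wedge\alpha$ is zero.
\end{lemma}
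\begin{proof}
For a harmonic bundle, the K\"ahler identities on the complete manifold $U$ show that $D$ and $D''$ have the same $L^2$ harmonic forms. The reduced cohomology of $D''$ does not depend on the metric. It is unchanged when the Higgs field is multiplied by $\lambda\in\CC^*$, as one sees by multiplying $(a,b)$-forms by $\lambda^a$. So $L^2$-Betti numbers are constant along such rescalings. We use this twice, together with Theorem \ref{BJ} for the representation $V^*$ of the residually finite group $\Gamma$:
\[
b_p(V_t\otimes V_s^*)=b_p(V_{t-s}\otimes V^*)=N\,b_p(V_{t-s})=N\,b_p(V).
\]
This is independent of $t$. Hence Lemma \ref{family} applies, at $t=s$, to the cellular complexes of $V_t\otimes V_s^*$.

The derivative of the cellular differential induces the connecting homomorphism of the first order deformation of this local system. In de Rham cohomology the same connecting homomorphism is left multiplication by $\dot D$ on $\overline H^*(\End V_s)$. It is therefore zero. We apply it to $\alpha\otimes\mathrm{id}$.
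\end{proof}

The following computation is a version of Hitchin's remark \cite{Hit87} that $\|\varphi\|^2$ is a moment map.

\begin{lemma}\label{annihilator}
For every $s$ the class of $\omega_s-\omega_0$ belongs to $\cA$.
\end{lemma}
\begin{proof}
Put $u=h^{-1}\dot h$. The derivatives of $\partial_h$, $\varphi$ and $\varphi^*$ are $\partial_hu$, $\varphi$ and $\varphi^*+[\varphi^*,u]$. So
\[
\dot D=\varphi+\varphi^*+D'u,\qquad\dot\omega=2i\tr(\varphi\wedge\varphi^*)+i\tr(\varphi\wedge[\varphi^*,u]).
\]
Let $\beta=\varphi^*+\frac12D'u$. Then $D'\beta=0$ and
\[
D''\beta=[\varphi,\varphi^*]+\tfrac12D''D'u=\tfrac12D\dot D=0,
\]
so $\beta$ is $D$-closed. We have $\dot D=\varphi-\varphi^*+2\beta$. Since $\tr(\beta\wedge\beta)=0$ and $\varphi^*\wedge\varphi^*=0$, we get
\[
2i\tr(\dot D\wedge\beta)=2i\tr\big((\varphi-\varphi^*)\wedge\beta\big)=\dot\omega-i\,\partial\tr\big((\varphi-\varphi^*)u\big).
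\]
The last term is $d$-closed and $\partial$-exact, hence $d$-exact by the $\partial\db$-lemma. Thus $\dot\omega$ is cohomologous to $2i\tr(\dot D\wedge\beta)$.

If $\alpha$ is a closed $L^2$ form on $U$, then $\dot D\wedge\alpha$ is a limit of exact forms by Lemma \ref{cupzero}. The same is true after multiplying by the bounded closed form $\beta$ and taking the trace. So $[\dot\omega]\in\cA$ for every $s$, and we integrate.
\end{proof}

\subsection{A potential with bounded gradient}

\begin{lemma}\label{potential}
There are a smooth function $b$ on $U$ and a constant $C$ such that $db$ and $i\partial\db b$ are bounded for $\omega$, and such that for every $s$
\[
\omega_0\leq C\,\big(i\partial\db b+e^{-2s}\omega_s\big).
\]
\end{lemma}
\begin{proof}
Choose a basis $e_1,\dots,e_N$ of flat sections of $V$ on $U$. Put $w_k=e_1\wedge\cdots\wedge e_k$ and $b=\sum_k\log|w_k|^2$, the norms being those of $h_0$. On a holomorphic disk with coordinate $z$ write $\theta=A\,dz$. A flat section $w$ of an exterior power of $V$ satisfies $\partial_hw=-\theta w$ and $\db w=-\theta^*w$. Hence $\partial_z|w|^2=-2\langle Aw,w\rangle$, so $db$ is bounded, and
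\[
\partial_z\partial_{\bar z}\log|w|^2=2\,\frac{|(Aw)^\perp|^2+|(A^*w)^\perp|^2}{|w|^2}.
\]
Here $\perp$ denotes the component orthogonal to $w$. In an orthonormal frame adapted to the flag of the $e_k$ this gives
\[
\partial_z\partial_{\bar z}b=2\sum_{j\neq l}|j-l|\,|A_{jl}|^2 .
\]
In particular $i\partial\db b$ is bounded.

Let $\lambda_j$ be the eigenvalues of $A$. A diagonal nilpotent matrix is zero. By homogeneity and compactness there is therefore a constant $C$, depending only on $N$, such that
\[
|A|_{h_0}^2\leq C\Big(\sum_{j\neq l}|A_{jl}|^2+\sum_j|\lambda_j|^2\Big).
\]
Finally, Schur's inequality holds for every Hermitian metric. So $\sum_j|\lambda_j|^2\leq|A|_{h_s}^2=e^{-2s}|\varphi_s(\partial_z)|_{h_s}^2$.
\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}
Fix $s$ such that $Ce^{-2s}\leq\frac12$, and consider the closed form on $U$
\[
\eta=i\partial\db\big(Cb+\tfrac12\psi\big)+Ce^{-2s}(\omega_s-\omega_0).
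\]
By Lemmas \ref{potential} and \ref{kahlerclass},
\[
\eta\geq(1-Ce^{-2s})\,\omega_0+\tfrac12i\partial\db\psi\geq\tfrac12\omega,
\]
and $\eta$ is bounded by a multiple of $\omega$. So $\eta$ is a complete K\"ahler metric with the same reduced $L^2$-cohomology as $\omega$.

Cup product with $\eta$ is zero on this cohomology. Indeed the first term of $\eta$ is the differential of a bounded form, and the second is covered by Lemma \ref{annihilator}. Let $\alpha$ be a square integrable $p$-form which is harmonic for $\eta$. Then $\eta\wedge\alpha$ is harmonic and has zero class, so $\eta\wedge\alpha=0$. If $p<n$ this implies $\alpha=0$. \qed

\section{The ambient variety is homogeneous}\label{secHomogeneous}

In this section $(Y,\Gamma,U,X)$ is a Kleinian group of automorphisms of dimension $n$, with $\Gamma$ torsion free, $U$ Stein and $K_X$ ample. Proposition \ref{linear} and Theorem \ref{vanishing} give
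\begin{equation}\label{singer}
b_p^{(2)}=0\quad\text{for }p<n.
\end{equation}

\subsection{The anticanonical bundle}

\begin{proposition}\label{big}
The line bundle $K_Y^{-1}$ is big. The group $\Aut(Y)$ has finitely many components, and $\Aut^0(Y)$ is a linear algebraic group.
\end{proposition}
\begin{proof}
By Theorem \ref{thmD} and \eqref{singer} we have $\chi(X,K_X^{m+1})\leq b_n^{(2)}\,h^0(Y,K_Y^{-m})$. The left hand side grows like $m^n$, so $K_Y^{-1}$ is big.

Choose an ample divisor $A$ and an integer $m$ such that $-mK_Y-A$ is effective. For $g\in\Aut(Y)$ the class $-mK_Y-g^*A$ is effective too, so $g^*A\cdot A^{n-1}\leq-mK_Y\cdot A^{n-1}$. Only finitely many ample classes in $\NS(Y)$ satisfy this bound. So the stabilizer of the class of $A$ has finite index in $\Aut(Y)$, and it has finitely many components by \cite{Lie78}. Lastly, $\Aut^0(Y)$ acts faithfully on $H^0(Y,K_Y^{-m})$ when this linear system defines a birational map onto its image.
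\end{proof}

We put $G=\Aut^0(Y)$. Passing to a finite index subgroup, we assume from now on that $\Gamma\subset G$.

\subsection{Proportionality}
The next lemma is a form of Hirzebruch's proportionality principle.

\begin{lemma}\label{proportionality}
Let a connected linear algebraic group $G$ act on a connected projective manifold $W$. Let $M$ be a connected compact complex manifold with a $(G,W)$-structure. There is a ring homomorphism $\Theta:H^*(W,\CC)\to H^*(M,\CC)$ which sends the Chern classes of every $G$-equivariant vector bundle $F$ on $W$ to those of the induced bundle $F_M$. If the number $c_M=\int_M\Theta[\mathrm{pt}]$ is nonzero, then the image of the developing map meets every closed $G$-orbit.
\end{lemma}
\begin{proof}
The structure gives a flat principal $G$-bundle on $M$ and a section of the associated bundle with fiber $W$. We get a map $M\to EG\times_GW$, hence a homomorphism $H_G^*(W)\to H^*(M)$ compatible with Chern classes. It kills $H^{>0}(BG)$, by Chern--Weil theory for the flat bundle associated with the reductive quotient of $G$. Since $W$ is smooth and projective, the spectral sequence of $EG\times_GW\to BG$ degenerates \cite{Del68}. So $H^*(W)$ is the quotient of $H^*_G(W)$ by the ideal generated by $H^{>0}(BG)$. This defines $\Theta$.

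A closed orbit $O$ is also smooth and projective, so the class of a point of $O$ lifts to $H_G^*(O)$. The Gysin image of this lift is a class in $H^*_G(W)$ which lifts $[\mathrm{pt}]$ and vanishes on $W\setminus O$. If the developing map avoids $O$, we conclude that $\Theta[\mathrm{pt}]=0$.
\end{proof}

\subsection{Closed orbits}
We recall a consequence of the cone theorem. If a projective manifold $M$ contains no rational curve, then $K_M$ is nef. If moreover $K_M$ is big, then it is ample: write $K_M\equiv A+B$ with $\mathbf Q$-divisors $A$ ample and $B$ effective, and note that $K_M+\varepsilon B$ is nef for small $\varepsilon>0$.

\begin{proposition}\label{homogeneous}
The group $G$ acts transitively on $Y$.
\end{proposition}
\begin{proof}
Let $W$ be a closed orbit of $G$ and $k$ its dimension. It is a flag variety. Lemma \ref{proportionality} gives $K_X^n=c_X\,K_Y^n$, so $c_X\neq0$ and $W$ meets $U$. As $\Gamma$ acts freely on $U$, we have $k\geq1$.

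Let $M$ be a component of $X_W=(U\cap W)/\Gamma$. It has a $(G,W)$-structure, and the equivariant bundle $K_Y|_W$ induces the ample bundle $K_X|_M$. Hence
\[
c_M\,(K_Y|_W)^k=(K_X|_M)^k>0,
\]
and $c_M\neq0$. Since $W$ is Fano, $K_M^k=c_M\,K_W^k\neq0$. A rational curve in $M$ would lift to the Stein manifold $U$, so there is none. Thus $K_M$ is nef with nonzero top intersection, hence big, hence ample.

We can now apply Proposition \ref{bers} to $W$. Its left hand side is positive for large $m$. If $k<n$, its right hand side is zero by \eqref{singer}. So $k=n$ and $W=Y$.
\end{proof}

\section{Domains in flag varieties}\label{secFlag}

\subsection{Statement}

\begin{proposition}\label{flag}
Let $(Y,\Gamma,U,X)$ be a Kleinian group of automorphisms with $K_X$ ample. Suppose that $Y$ is a flag variety and that $\Gamma$ is a torsion free subgroup of $G=\Aut^0(Y)$. Then $(Y,\Gamma,U,X)$ is standard.
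\end{proposition}

That $X$ is locally symmetric is a case of McKay's theorem \cite[Theorem 10]{McK25}. We also need to identify the developing map. So we include a proof, which follows the method of Kobayashi--Ochiai \cite{KO81}.

Write $Y=\prod Y_j$ and $G=\prod G_j$ with $G_j$ simple. Both $Y$ and $X$ carry K\"ahler--Einstein metrics, the latter by the theorem of Aubin and Yau. We will use the following fact \cite[Chapter V]{Kob87}: the slope of a holomorphic subbundle of a Hermitian--Einstein bundle is at most the slope of the bundle, and in case of equality the subbundle is parallel.

\subsection{Splitting}
Let $F\subset TY$ be a nonzero $G$-invariant subbundle. Put
\[
\delta_Y=\Big(\frac{c_1(F)}{\rk F}-\frac{c_1(TY)}n\Big)\cdot(-K_Y)^{n-1},\qquad
\delta_X=\Big(\frac{c_1(F_X)}{\rk F}-\frac{c_1(TX)}n\Big)\cdot K_X^{n-1}.
\]
Both numbers are $\leq0$. Lemma \ref{proportionality} gives $K_X^n=(-1)^nc_X(-K_Y)^n$, so $(-1)^nc_X>0$. It also gives $\delta_X=(-1)^{n-1}c_X\delta_Y=-|c_X|\,\delta_Y$. So both numbers vanish. Therefore $F_X$ is parallel, and in particular integrable.

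The parabolic subgroup defining $Y_j$ determines a grading of the Lie algebra $\fg$ of $G_j$. The piece $\fg_{-1}$ defines an invariant subbundle which generates $TY_j$ under brackets. Being integrable, it equals $TY_j$. Hence $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$, and $Y_j$ is an irreducible compact Hermitian symmetric space.

The subbundles $T_j\subset TX$ induced by the $TY_j$ are parallel. The universal cover $\widetilde X$ has no flat factor, so each $T_j$ is tangent to a product of de Rham factors. Thus $\widetilde X=\prod\Omega_j$ as a K\"ahler manifold. The developing map $\widetilde X\to U\subset Y$ is a product of local biholomorphisms
\[
\Dev_j:\Omega_j\to Y_j .
\]
We say that $\Dev_j$ is \emph{standard} if $\Omega_j$ is a bounded symmetric domain and $\Dev_j$ extends to an isomorphism $\Omega_j^\vee\to Y_j$.

\subsection{Factors of higher rank}

\begin{lemma}\label{higherrank}
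If $Y_j$ is not a projective space, then $\Dev_j$ is standard.
\end{lemma}
\begin{proof}
The algebra $\fg_0$ is reductive, acts irreducibly on $\fg_{-1}$ and contains the scalars. So it is its own normalizer in $\End(\fg_{-1})$. By Kobayashi--Nagano and Ochiai (see \cite{Och70}), its first prolongation
\[
\{A:\fg_{-1}\to\fg_0\ \text{linear}\ \mid\ A(x)y=A(y)x\}
\]
is $\fg_1$, and every local holomorphic vector field preserving the $\fg_0$-structure of $Y_j$ belongs to $\fg$. On $\fg_1$ the map $A\mapsto\tr A(\cdot)$ is injective, because it is a nonzero multiple of the Killing pairing.

The algebra $\fg_0$ defines a holomorphic subbundle $\fl\subset\End T_j$. It is self-dual for the trace form, so it has degree zero and is parallel. The curvature $R(x,\bar y)$ of $\Omega_j$ therefore normalizes $\fl$, and so lies in $\fl$. By the Bianchi identity $R(\cdot,\bar y)$ belongs to the first prolongation of $\fl$. It is thus determined by its trace, which is a constant multiple of the metric. As $\fl$ and the metric are parallel, so is $R$. Hence $\Omega_j$ is a bounded symmetric domain.

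The group $\Aut^0(\Omega_j)$ is generated by transvections, and these preserve $\fl$. So its vector fields are pulled back from $\fg$ by $\Dev_j$. We obtain an action on $Y_j$ of the simply connected group with the complexified Lie algebra. For $o\in\Omega_j$, the isotropy algebra at $\Dev_j(o)$ is the parabolic algebra of fields vanishing at $o$. The orbit of $\Dev_j(o)$ is therefore open and isomorphic to $\Omega_j^\vee$. Being compact, it is $Y_j$. This isomorphism agrees with $\Dev_j$ near $o$, hence on $\Omega_j$.
\end{proof}

\subsection{Factors of rank one}

\begin{lemma}\label{rankone}
If $Y_j=\PP^k$, then $\Omega_j$ is the unit ball of $\CC^k$.
\end{lemma}
\begin{proof}
This is clear for $k=1$. For $k\geq2$, Lemma \ref{proportionality} gives
\[
\big(2(k+1)c_2(T_j)-k\,c_1(T_j)^2\big)\cdot K_X^{n-2}=0 .
\]
The curvature of $T_j$ is pulled back from $\Omega_j$. By the formula of Chen--Ogiue \cite{CO75}, the Chern--Weil integrand of this number is a positive multiple of the squared norm of the Bochner tensor of the Einstein manifold $\Omega_j$. So $\Omega_j$ has constant negative holomorphic sectional curvature.
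\end{proof}

\subsection{Proof of Proposition \ref{flag}}
All the $\Omega_j$ are now irreducible bounded symmetric domains. A finite index subgroup $\Lambda$ of $\pi_1(X)$ is a product of irreducible torsion free cocompact lattices in $\prod\Aut^0(\Omega_j)$. For each $j$, either the projection of $\Lambda$ to $\Aut^0(\Omega_j)$ is dense, or it is one of these direct factors \cite[Chapter V]{Rag72}.

Suppose that $Y_j=\PP^k$. Compare the flat projective structure defined by $\Dev_j$ with the usual one on the ball. Their difference is a holomorphic section of $\mathrm{Sym}^2T_j^*\otimes T_j$ if $k\geq2$, and of $(T_j^*)^{2}$ if $k=1$. It is invariant under the projection of $\Lambda$.
\begin{enumerate}
\item If this projection is dense, the section is invariant under $\Aut^0(\Omega_j)$. The center of the isotropy group of a point acts on the fiber with nonzero weight, so the section is zero and $\Dev_j$ is standard.
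\item If the projection is discrete and $k\geq2$, then $\Dev_j$ is standard by the theorem of Mok--Yeung \cite{MY93} (see also \cite{Kli01}): the usual flat projective structure of a compact ball quotient of dimension $\geq2$ is the only one compatible with its complex structure.
\end{enumerate}

Number the remaining factors $1,\dots,r$. Each of them is a disk, acted on by a surface group $\Lambda_j$ which is a direct factor of $\Lambda$. Let $\Omega$ be the product of the other factors. Then $\Lambda=\Lambda_0\times\Lambda_1\times\cdots\times\Lambda_r$, where $\Lambda_0$ is a lattice in $\Aut(\Omega)$. By the above and Lemma \ref{higherrank}, we can identify $Y$ with $\Omega^\vee\times(\PP^1)^r$ in such a way that
\[
U=\Omega\times D_1\times\cdots\times D_r,\qquad D_j=\Dev_j(\Omega_j).
\]

An element of $\Lambda$ which acts trivially on a factor of $\widetilde X$ has trivial holonomy on the corresponding factor of $Y$. So the image of $\Lambda$ in $\Gamma$ is a product $\Gamma_0\times\cdots\times\Gamma_r$, with $\Gamma_0=\Lambda_0$, and it has finite index. For $j\geq1$ the group $\Gamma_j$ acts freely, properly discontinuously and cocompactly on $D_j$. Hence $D_j$ is open and closed in the domain of discontinuity of $\Gamma_j$, so it is a component. The curve $D_j/\Gamma_j$ has genus at least two because $K_X$ is ample. \qed

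\section{Proofs of the main results}\label{secProofs}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thmA}]
The manifold $X$ contains no rational curve, so $K_X$ is ample. The hypotheses and the conclusion are unaffected by passing to a finite index subgroup. By Theorem \ref{BL} we may assume that $\Gamma$ is torsion free, and by Proposition \ref{big} that $\Gamma\subset\Aut^0(Y)$. By Proposition \ref{homogeneous}, $Y$ is homogeneous under a linear algebraic group, so it is a flag variety. Proposition \ref{flag} concludes.
\end{proof}

\subsection{Universal covers}

\begin{proof}[Proof of Corollary \ref{corB}]
We replace $Y$ by an equivariant resolution of the component containing $\widetilde X$; this does not modify $\widetilde X$. Again $X$ has no rational curve and $K_X$ is ample. By Theorem \ref{BL} and Proposition \ref{linear}, a finite index subgroup of $\pi_1(X)$ has a faithful semisimple representation. By Eyssidieux's theorem \cite{Eys04}, the universal cover of a projective manifold with such a fundamental group is holomorphically convex. As $\widetilde X$ contains no compact curve, it is Stein.

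Theorem \ref{thmA} gives $\widetilde X=\Omega\times D_1\times\cdots\times D_r$. Each $D_i$ is simply connected and covers a hyperbolic curve, so it is biholomorphic to a disk.
\end{proof}

\subsection{Birational groups}

\begin{proof}[Proof of Corollary \ref{corC}]
After passing to a finite index subgroup, $\Gamma$ is Zariski dense in a connected algebraic group $G\subset\Aut^0(Y')$. This group acts rationally on $Y$. Let $B\subset G\times Y$ be the open set on which $(g,y)\mapsto(g,gy)$ is a local isomorphism. For $g$ in a dense Zariski open subset of $G$, the fiber over $g$ of the graph of this map is the graph of $g$. For such $g$, Zariski's main theorem shows that $(g,y)\in B$ as soon as $g$ is a local isomorphism at $y$. We may take $g\in\Gamma$. So $U$ is contained in the projection $Y_0\subset Y$ of $B$, which is the open set of $G$-regular points in the sense of Weil.

By Weil's theorem (see \cite{Kra18}), $Y_0$ embeds equivariantly as an open subset of a smooth $G$-variety $Y_1=G\cdot Y_0$. A normal variety has only finitely many maximal quasi-projective open subsets \cite{Ben13}, and the connected group $G$ preserves each of them. One of them contains $Y_0$, so $Y_1$ is quasi-projective. By \cite{Bri17} and equivariant resolution, it has a smooth projective equivariant compactification $Y_2$. The map $Y\dashrightarrow Y_2$ is a geometric conjugation to a Kleinian group of automorphisms, and Theorem \ref{thmA} applies.
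\end{proof}

\end{document}
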